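\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\gD}{\mathfrak D}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nr}{\mathrm{nr}}
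\newcommand{\eps}{\varepsilon}

\begin{document}

\title[3-Selmer groups of quadratic twists]
{Mean values of 3-Selmer groups of quadratic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$. We prove that the $3$-Selmer groups
of the quadratic twists of $E$ have bounded average size, with no hypothesis
on the Galois module $E[3]$. The proof converts $3$-Selmer classes into
$2$-torsion classes of the cubic algebras defined by a pencil of binary cubic
forms, and converts these into rational points on conics. It also shows that
the $2$-torsion of the class groups in such a pencil has bounded average size.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $E:y^2=\psi(x)$ be an elliptic curve, where $\psi\in\Z[x]$ is a monic
cubic. For a square-free integer $D$ let $E_D$ be the twist $Dy^2=\psi(x)$.
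Take a finite set $S$ of primes containing $2$, $3$ and the primes of bad
reduction of $E$. We define
\[
\cH(D):=\{\xi\in H^1(\Q,E_D[3])\mid
\text{$\xi$ is unramified at all $p\notin S$ with $p\nmid D$}\}.
\]
This finite group contains the Selmer group $\Sel_3(E_D)$.
Our main result is the following.

\begin{thm}\label{thm:main}
For every $E$ and $S$,
\[
\sum_{|D|\le X}\#\cH(D)=O(X)\qquad(X\to\infty).
\]
In particular $\#\Sel_3(E_D)$ has bounded average.
\end{thm}

\begin{cor}\label{cor:main}
\begin{enumerate}[{\rm (1)}]
\item The $3$-torsion of the Tate--Shafarevich group of $E_D$ has bounded
average size. The number of $|D|\le X$ with $\dim\Sel_3(E_D)\ge r$ is
$O(3^{-r}X)$, uniformly in $r$.
\item Let $k_D=\Q(E[3],\sqrt D)$. Then
$\#\Hom_{\Gal(k_D/\Q)}(\Cl(k_D),E_D[3])$ has bounded average.
\end{enumerate}
\end{cor}

For a general $E$ the heuristics of Poonen and Rains \cite{PR} suggest that
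the average of $\#\Sel_3(E_D)$ is $4$. We do not determine the average, nor
do we prove that it exists.

The proof rests on a mean value theorem for a thin family of cubic fields.
Let $P_1,P_2$ be integral binary cubic forms. For $t=(t_1,t_2)$ put
$f_t=t_2P_1-t_1P_2$, and let $\gD(t)$ be the discriminant of $f_t$.
We call the pencil $(f_t)$ \emph{regular} if $P_1$ and $P_2$ have no common
root and the quartic $\gD$ has four distinct roots. If $\gD(t)\neq0$ we denote
by $K_t$ the separable cubic algebra defined by $f_t$. In the next two theorems
$t$ runs through the primitive vectors of $\Z^2$ with $|t_1|,|t_2|\le T$.

\begin{thm}\label{thm:pencil}
For every regular pencil,
\[
\sum_{t:\ f_t\ \mathrm{irreducible}}\#\Cl(K_t)[2]=O(T^2).
\]
\end{thm}

\begin{thm}\label{thm:hesse}
Let $(C_t)$ be the pencil of plane cubics spanned by $E$ and its Hessian. Then
\[
\sum_{t:\ C_t\ \mathrm{smooth}}\#\Sel_2(C_t)=O(T^2).
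\]
\end{thm}

The curves $C_t$ form the family of Rubin and Silverberg \cite{RS} with
$C_t[3]\cong E[3]$. Theorem \ref{thm:hesse} shows that their average rank is
bounded.

Cubic fields correspond to cohomology classes in quadratic twists of
$\Z/3\Z$. Thus the theorem of Davenport and Heilbronn \cite{DH} is a mean value
theorem for the twists of a module of dimension one over $\mathbb F_3$. The
same holds for its refinements with local conditions by Datskovsky--Wright
\cite{DW} and Taniguchi \cite{Ta}. All of them depend on the space of binary
cubic forms. Bhargava, Klagsbrun, Lemke Oliver and Shnidman \cite{BKLS} used
this space to average the Selmer group of a $3$-isogeny over quadratic twists.
Theorem \ref{thm:main} concerns modules of dimension two.

The closest earlier result is the bound $\sum\#\Cl(\Q(\sqrt D))[3]^2=O(X)$,
announced by Pagano (see \cite[Remark 7.1]{Ki}), which improves the exponent
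$23/18$ of Heath-Brown and Pierce \cite{HP}. By Scholz's reflection theorem it
is the case $E[3]\cong\Z/3\Z\times\mu_3$ of Theorem \ref{thm:main}. We have not
seen Pagano's proof and do not use his result. The main new case is the
general one, in which $E[3]$ is irreducible. As far as we know, no such bound
was available for an irreducible $E[p]$ with $p$ odd. In quadratic twist
families the $2$-part is understood through the work of Heath-Brown \cite{HB},
Kane \cite{Ka} and Smith \cite{Sm}, and odd primes have been treated over
function fields by Ellenberg and Landesman \cite{EL}. Bhargava and Shankar
\cite{BS} obtained the average $4$ in the family of all elliptic curves.
For the $2$-torsion of cubic fields see \cite{Bh}, and \cite{SSS} for a thin
family of a different kind.

Several of our tools are borrowed. The invariant theory of the Hesse pencil is
classical \cite{AD,Fi}, and a link between binary cubic forms and $2$-descent
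on curves with a point of order three appears in \cite{BHo}. Representing a
$2$-torsion class by a small element of square norm is the idea of
\cite{BSTTTZ}. We count points on conics by covering them with lattices, as
Browning and Heath-Brown do in \cite{BHB}, and we average the number of
lattices by the method of Erd\H os and Shiu \cite{Er,Sh}.

The argument runs as follows. Section \ref{sec:notation} fixes measures and
proves two counting lemmas. In Section \ref{sec:parameter} we attach a lattice
of rank three to each class in $\cH(D)$. The invariants of a short vector give
a parameter $t$ of size $X^{1/2}$ and a point on a twist of $C_t$. In Section
\ref{sec:local} we bound the number of these points by a weighted number
$\cN(t)$ of square classes in $K_t$. In Section \ref{sec:conic} we represent
each square class by a binary quadratic form $q$ of size $X^{1/3}$ whose
resultant with $f_t$ is a square. There are $O(X)$ forms $q$. For fixed $q$ the
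condition on $t$ defines a conic, which on average has $O(1)$ points in our
range. Section \ref{sec:mean} deduces the theorems.

\section{Notation and measures}\label{sec:notation}

For a place $v$ of $\Q$ we extend $|\ |_v$ to $\overline\Q_v$, and normalize
$\ord=\ord_p$ by $\ord p=1$. We write $\|x\|_v$ for the maximum norm and put
$\|x\|=\|x\|_\infty$. The symbol $\log_v$ means the logarithm to base $p$ if
$v=p$ and the natural logarithm if $v=\infty$, and $\log^+=\max(0,\log)$.
The number of prime factors of $g$ is $\omega(g)$. Implied constants, and
constants called $c_0$, may depend on $E$, on the pencil, on $S$ and on $\eps$.
We are free to enlarge $S$, since this enlarges $\cH(D)$.

Let $W$ be a three-dimensional vector space over $\Q$. A basis determines the
usual measure $dw$ on each $W_v=W\otimes\Q_v$. For independent linear forms
$a_1,a_2,a_3$ on $W\otimes\overline\Q_v$ we put
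$da=|\det(a_1,a_2,a_3)|_v\,dw$. A \emph{box} is a set
\[
\{w\in W_v\mid |a_j(w)|_v\le c_j\ (j=1,2,3)\}.
\]
Its volume for $da$ is at most $c_1c_2c_3$ if $v$ is finite, and is
$O(c_1c_2c_3)$ if $v=\infty$. An \emph{adelic box} is a product of boxes, almost
all of which are the standard lattice. Its volume is the product of the local
volumes for $dw$. This product does not change if each $dw$ is multiplied by
$|c|_v$ for one $c\in\Q^\times$.

We shall use the following dissection. Let $0<\beta\le\alpha^2$. Then
\begin{equation}\label{eq:hyperbola}
\begin{gathered}
\text{$|U|_v,|V|_v\le\alpha$ and $|UV|_v\le\beta$ imply one of
$O(1+\log_v(\alpha^2/\beta))$}\\
\text{conditions of the form $|U|_v\le u$, $|V|_v\le2\beta/u$.}
\end{gathered}
\end{equation}
At $v=\infty$ take $u=2^{-i}\alpha$. At a finite place $U$ will always have
bounded degree over $\Q_v$. We then take $u=\max(|U|_v,\beta/\alpha)$, and the
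factor $2$ can be omitted.

\begin{lem}\label{lem:box}
Let $\mathcal B$ be an adelic box.
\begin{enumerate}[{\rm (1)}]
\item If $\vol\mathcal B\ge8$, then $\mathcal B$ contains a non-zero vector of $W$.
\item A smooth conic in $\PP(W)$ has $O(1+(\vol\mathcal B)^{1/3})$ rational
points represented by a vector of $W\cap\mathcal B$. The constant is absolute.
\end{enumerate}
\end{lem}
\begin{proof}
The finite components of $\mathcal B$ define a lattice in $W$, and (1) is
Minkowski's theorem. For (2), choose real coordinates in which the archimedean
box lies in the unit ball and the lattice has covolume $\gg1/\vol\mathcal B$.
The conic gives a convex curve on the unit sphere, whose length and total
geodesic curvature are bounded. Cut it into $O(m)$ arcs on which both are at
most $1/m$. Three vectors of the ball lying over one arc have determinant
$O(m^{-3})$. Three distinct points of a conic are independent. So for a
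suitable $m\asymp1+(\vol\mathcal B)^{1/3}$ each arc carries at most two of our
points.
\end{proof}

\begin{lem}\label{lem:sieve}
Let $F$ be an integral form in $N=2$ or $3$ variables which is a product of at
most two coprime non-singular forms. Let $A\ge1$. For each $p$ let $r_p\ge0$ be
a function on the primitive $x\in\Z_p^N$ with $F(x)\ne0$. Assume that
\begin{enumerate}[{\rm (a)}]
\item $r_p(x)=1$ if $p\nmid F(x)$;
\item where $\ord F(x)=j$, the function $r_p$ is at most $A(1+j)^A$ and
depends only on $x\bmod p^{j+1}$;
\item for $p>A$, the mean of $r_p$ on the set $\ord F(x)=1$ is at most $1$.
\end{enumerate}
Then, with a constant depending only on $F$ and $A$,
\[
\sum_{\substack{x\in\Z^N\ \mathrm{primitive}\\ \|x\|\le Q,\ F(x)\ne0}}
\Bigl(1+\log^+\frac{\|x\|^{\deg F}}{|F(x)|}\Bigr)^A\prod_pr_p(x)\ll Q^N.
\]
\end{lem}
\begin{proof}
We first show that the sum of $\prod r_p(x)$ over a cube of side
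$L\ge Q^{1/2}$ contained in $\|x\|\ll Q$ is $O(L^N)$.

Let $\nu_p\ll1/p$ be the density of $p\mid F(x)$. For $j\ge2$ the primitive $x$
with $p^j\mid F(x)$ have density $O(\min(p^{-2},p^{-j/2}))$. Let $\rho(p^j)$ be
the integral of $r_p$ over the primitive $x$ with $\ord F(x)=j$. Let $\rho^*$
be the multiplicative function with $\rho^*(p^j)=\rho(p^j)/(1-\nu_p)$, and put
$V(y)=\prod_{p<y}(1-\nu_p)$. In both definitions we omit the factor $1-\nu_p$
for the finitely many $p$ with $\nu_p>1/2$. By (c) we have
$\rho^*(p)\le\nu_p+O(p^{-2})$.

Put $z=Q^{1/100}$. Write $|F(x)|$ as a product of powers of increasing primes.
Let $m$ be the longest initial product with $m\le z$, and let $P$ be the next
prime ($P=\infty$ if there is none). For $y\le z$, the upper bound sieve
\cite[Theorem 2.2]{HR}, applied in residue classes modulo $m^2$, shows that the
sum of $\prod_{p\mid m}r_p(x)$ over the $x$ with given $m$ and with $P>y$ is
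$O(L^NV(y)\rho^*(m))$. Let $K$ be a large constant. There are three cases.

If $P>z^{1/2}$, the primes $p\ge P$ contribute a bounded factor. We take
$y=z^{1/2}$ and use $\sum_{m\le z}\rho^*(m)\ll1/V(y)$.

Suppose that $e^{8K}<P\le z^{1/2}$ and $m>z^{1/2}$. Define $j$ by
$y=z^{1/(j+1)}<P\le z^{1/j}$. The primes $p\ge P$ contribute at most $c_0^j$,
with $c_0$ independent of $K$. Rankin's trick with exponent
$Kj/\log z\le1/8$ gives $\sum_m\rho^*(m)\ll_Ke^{-Kj/2}/V(y)$. The sum over $j$
converges when $K$ is large.

In the remaining case $F(x)$ is divisible by some $p^j$ with $j\ge2$ and
$z^\eta\le p^j\le z$, for a fixed $\eta>0$. Such $x$ form a proportion
$O(z^{-\eta/4})$ of the cube, while $\prod r_p(x)\ll Q^\eps$. This proves the
claim.

For $Q^{-1/2}\le\mu\le1$, the $x$ with $\|x\|\asymp Q$ and
$|F(x)|\le\mu^2Q^{\deg F}$ lie in $O(\mu^{1-N})$ cubes of side $\mu Q$. Hence
the sum of $\prod r_p(x)$ over them is $O(\mu Q^N)$. Since $|F(x)|\ge1$, dyadic
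summation in $\mu$ and in $\|x\|$ completes the proof.
\end{proof}

\section{The Hesse pencil and parameterization}\label{sec:parameter}

We embed $E$ in $\PP^2$ as the cubic $y^2z=\psi(x,z)$, with origin
$O=(0:1:0)$. The facts recalled here may be found in \cite{AD}.
The group $E[3]$ acts on $\PP^2$. Let $H\subset\SL_3(\overline\Q)$ be its
preimage, of order $27$, and let $G$ be generated by $H$ and the reflection
$y\mapsto-y$. The nine reflecting lines of $G$ are called \emph{mirrors}.
The pencil spanned by $E$ and its Hessian has four singular members, which are
triangles. Two mirrors meet only at a vertex of a triangle, and $H$ acts freely
on the non-zero vectors not lying over a vertex.

For each triangle there are coordinates $X_1,X_2,X_3$ in which the triangle is
$X_1X_2X_3=0$ and our reflection interchanges $X_1$ and $X_2$. The group $H$ is
generated by the cyclic permutation and
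$\operatorname{diag}(1,\zeta_3,\zeta_3^2)$. The invariants of $G$ are generated by
\[
\sigma=\sum X_i^3,\qquad\pi=X_1X_2X_3,\qquad\tau=\sum_{i<j}X_i^3X_j^3 .
\]
For $H$ we must add $J_0=\prod_{i<j}(X_i^3-X_j^3)$, the product of the mirrors.
Its square is the discriminant of $U^3-\sigma U^2+\tau U-\pi^3$, that is,
\begin{equation}\label{eq:syzygy}
J_0^2=-4\tau^3+\sigma^2\tau^2+18\sigma\pi^3\tau-4\sigma^3\pi^3-27\pi^6 .
\end{equation}

The groups $G$ and $H$ are Galois stable. So we may replace these generators by
integral forms $s=(s_1,s_2)$, $e$ and $J$ in $x,y,z$, of degrees $3$, $6$ and
$9$. After rescaling $e$ and $J$ we have
\[
J^2=\Phi(e;s),
\]
where $\Phi$ is a monic cubic in $e$ with coefficients in $\Z[s_1,s_2]$. We
enlarge $S$ so that the four changes of coordinates and of generators are
defined and invertible over the $S$-integers of a number field unramified
outside $S$.

Put $P_j(x,z)=s_j(x,0,z)$ and $f_t=t_2P_1-t_1P_2$. On the mirror $X_1=X_2$ we
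have $(\sigma,\pi)=(2X_1^3+X_3^3,\,X_1^2X_3)$. Hence this pencil is regular, and
$\gD$ is a constant multiple of $\pi(\sigma^3-27\pi^3)$. The discriminant of
$\Phi(\,\cdot\,;t)$ is a constant multiple of $\gD(t)^3$, and
$\Phi(\,\cdot\,;t)$ has no triple root when $t\neq0$.

Let $\gD(t)\ne0$ and let $\varrho$ be a root of $f_t$, viewed as a vector on the
mirror. Then $s(\varrho)=\mu t$ with $\mu\ne0$, and $e(\varrho)/\mu^2$ is a root
of $\Phi(\,\cdot\,;t)$. Every root arises in this way, since a root of
\eqref{eq:syzygy} gives a cubic in $U$ with a double root. Therefore
\[
K_t=\Q[\theta]/(\Phi(\theta;t)).
\]

For square-free $D$ put $\iota(x,y,z)=(x,y/\sqrt D,z)$. The cubic
$y^2z=D\psi(x,z)$ is a model of $E_D$, and $H_D=\iota^{-1}H\iota$ is the
preimage of $E_D[3]$ in $\SL_3$. Its invariants
\[
s_D=D\,s\circ\iota,\qquad e_D=D^3e\circ\iota,\qquad J_D=D^{9/2}J\circ\iota
\]
have integral coefficients and satisfy $J_D^2=D^3\Phi(e_D/D;s_D)$.

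\begin{defn}\label{defn:P}
Let $\cP(X)$ be the set of $(t,g,D,n)$, where $t\in\Z^2$ is primitive with
$\gD(t)\neq0$, $g\ge1$ and $n$ are integers and $D$ is square-free, which
satisfy the following conditions. We put $d=Dg^2$ and
$\lambda=n-d\theta\in K_t$.
\begin{enumerate}[{\rm (1)}]
\item $\Nm\lambda=d^3\Phi(n/d;t)$ is a non-zero square.
\item $|D|\le X$, $g\|t\|\le c_0X^{1/2}$ and $|n|\le c_0X^2$.
\item If $p\notin S$ and $p\nmid g$, then $p\nmid\gcd(n,d)$. If moreover two
conjugates $\theta_2,\theta_3\in\overline\Q_p$ of $\theta$ are congruent, then
$\min(\ord\lambda_2,\ord\lambda_3)\in3\Z$.
\item If $p\notin S$ and $p\mid g$, then either $p\nmid n$, or else
$\ord g=1$, $\ord d=3$ and $p^3\mid n$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:parameter}
If $c_0$ is large enough, then
$\sum_{|D|\le X}\#\cH(D)\ll X+\#\cP(X)$.
\end{prop}
\begin{proof}
If $p\notin S$ divides $D$, inertia acts on $E_D[3]$ through $\pm1$
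non-trivially, so $H^1(\Q_p,E_D[3])=0$. Also $H^1(\R,E_D[3])=0$. The classes
which are trivial at $S$ form a subgroup of bounded index in $\cH(D)$. It
suffices to count these. Let $\xi$ be one of them.

\emph{The lattice.} At every place $\xi$ lifts to a class in $H^1(\Q_v,H_D)$,
which we take to be trivial if $v\in S$, $v\mid D$ or $v=\infty$, and unramified
otherwise. The obstruction to a global lift lies in
$H^2(\Q,\mu_3)\subset\operatorname{Br}(\Q)$ and vanishes locally. Hence $\xi$
lifts to a cocycle $\tilde\xi$ with values in $H_D$. At $p$ this differs from
the local lift by an element $c_p\in H^1(\Q_p,\mu_3)=\Q_p^\times/\Q_p^{\times3}$,
which is a unit for almost all $p$. Twisting $\tilde\xi$ by a rational number,
we may assume that every $c_p$ is a unit. Put
\[
W=\{w\in\overline\Q^3\mid\tilde\xi_\phi\,\phi(w)=w
\text{ for all }\phi\in\Gal(\overline\Q/\Q)\}.
\]
This is a $\Q$-form of $\overline\Q^3$ on which $s_D$, $e_D$, $J_D$ and the
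determinant take rational values.

If $p\in S$ or $p\mid D$, an element of $H_D$ identifies $W_p$ with
$c_p^{1/3}\Q_p^3$, and we let $\Lambda_p$ correspond to $c_p^{1/3}\Z_p^3$. For
the other $p$ we have $H_D\subset\SL_3(\Z_p^\nr)$ and $\tilde\xi$ is unramified,
and we put $\Lambda_p=W_p\cap(\Z_p^\nr)^3$. Each $\Lambda_p$ has covolume one,
by unramified descent in the second case. So they define a lattice
$\Lambda\subset W$ of covolume one on which the invariants are integral.
As $H_D$ has odd order, an element of $H_D$ identifies $W_\infty$ with $\R^3$.
Minkowski's theorem gives a primitive $w\in\Lambda$ whose real coordinates
satisfy $|x|,|z|\le|D|^{-1/6}$ and $|y|\le|D|^{1/3}$. Therefore
$\|s_D(w)\|\ll|D|^{1/2}$ and $|e_D(w)|\ll D^2$.

\emph{Degenerate vectors.} Suppose that $J_D(w)\gD(s_D(w))=0$. The nine flexes,
and likewise the nine mirrors, form a torsor under $E_D[3]$ with a rational
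point. If $s_D(w)=0$, then $w$ lies over a flex. If $\gD(s_D(w))\ne0$, then $w$
lies on exactly one mirror. In both cases the twisted Galois action fixes a
point of the torsor, so $\xi=0$.

Otherwise $w$ lies on a rational triangle. Let $M\subset E_D[3]$ be the subgroup
of order three preserving its sides. The sides form a torsor under $E_D[3]/M$,
and the side through $O$ is rational. The vector $w$ singles out one side,
either the only one containing it or the only one not containing it. Hence
$\xi$ comes from a class $\eta\in H^1(\Q,M)$, which is unramified at all
$p\notin S$ not dividing $D$. Apart from $O(1)$ values of $D$, the Galois group
acts on $M$ by a non-trivial quadratic character. A non-zero pair $\pm\eta$ then
corresponds to a cubic field with that quadratic resolvent, and its discriminant
is $O(|D|)$. Each field arises from $O(1)$ pairs $(D,M)$. There are $O(X)$ cubic
fields of discriminant $O(X)$ by \cite{DH}. So degenerate vectors account for
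$O(X)$ pairs $(D,\xi)$.

\emph{The remaining vectors.} Write $s_D(w)=gt$ with $t$ primitive and $g\geq1$,
and put $n=e_D(w)$. Then (1) and (2) of Definition \ref{defn:P} hold. The
quadruple $(t,g,D,n)$ determines the invariants of $w$ up to the sign of
$J_D(w)$. The invariants determine the $H_D$-orbit of $w$. This orbit is free,
so it determines the class of $\tilde\xi$. Thus at most two pairs $(D,\xi)$ give
the same quadruple. It remains to check (3) and (4). Let $p\notin S$. Note that
$s_1,s_2,e$ have no common non-trivial zero modulo $p$.

Let $p\mid D$. We may ignore the unit $c_p$ and take $w=(x,y,z)$ primitive in
$\Z_p^3$. If $p\nmid y$, then $n\equiv e(0,1,0)y^6\pmod p$ is a unit, and (3)
and (4) are clear. If $p\mid y$, then $s_D(w)\equiv D\,(P_1,P_2)(x,z)\pmod{p^2}$
and $\iota w$ is integral. This gives the second alternative of (4).

Let $p\nmid D$. The coordinates $X_i$ of $\iota w$ form a primitive vector over
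$\Z_p^\nr$. If $p\mid g$, then $n$ is a unit, which gives (4). If $p\nmid g$,
then $d$ is a unit. Suppose also that $k=\ord\gD(t)>0$. Choose the triangle for
which $\ord\pi=k$ and $\sigma$ is a unit. The right side of \eqref{eq:syzygy},
as a polynomial in $\tau$, has two roots of order $3k/2$, and their difference
has order $3k/2$. So
\[
\min(\ord\lambda_2,\ord\lambda_3)=\min(\ord\tau,3k/2).
\]
This is zero if $\tau$ is a unit. If $\tau$ is not a unit, then exactly two of
the $X_i$ are non-units, say $X_1$ and $X_2$. Then $k=\ord X_1+\ord X_2$, and
the minimum equals $3\min(\ord X_1,\ord X_2)$. This proves (3).
\end{proof}

\section{Local weights and square classes}\label{sec:local}

Until Lemma \ref{lem:coset}, $(f_t)$ is any regular pencil. We take $S$ to
contain $2$, $3$ and the primes modulo which it is not regular. No $f_t$ has a
triple root, since the discriminant is singular at such forms. The same holds
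modulo $p\notin S$.

Fix a primitive $t$ with $\gD(t)\ne0$ and put $K=K_t$. At each place $v$ we make
a change of variables in $\SL_2(\Z_p)$ if $v=p\notin S$, and in a fixed compact
subset of $\SL_2(\Q_v)$ otherwise. We choose it so that $f_t$ has leading
coefficient of size $\asymp\|t\|_v$, and hence bounded roots $r_1,r_2,r_3$. We
number the roots so that $r_2$ and $r_3$ are the closest. Then
\begin{equation}\label{eq:roots}
|r_1-r_2|_v\asymp|r_1-r_3|_v\asymp1,\qquad
\vartheta_v:=|r_2-r_3|_v\asymp(|\gD(t)|_v/\|t\|_v^4)^{1/2}.
\end{equation}
For $v\in S\cup\{\infty\}$ this follows by compactness. For $p\notin S$ all
these relations are equalities. Subscripts $1,2,3$ on elements of $K_v$ refer to
this numbering. We put $\kappa_v=1+\log_v^+(1/\vartheta_v)$.

Let $\cG$ be the kernel of
$\Nm:K^\times/K^{\times2}\to\Q^\times/\Q^{\times2}$, and let $\cG_v$ be its
local analogue, a group of bounded order. Let $p\notin S$ and
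$k=\ord\gD(t)>0$. Then $K_p=\Q_p\times L$, where $L=\Q_p[\varpi]$,
$\varpi=(r_2-r_3)/2$ and $\ord\varpi^2=k$. For $\delta=(\delta_1,\delta_L)\in\cG_p$,
Hilbert's Theorem 90 shows that $\delta_1$ is a square if and only if
\begin{equation}\label{eq:cmu}
\delta_L=c\mu^2\qquad(c\in\Q_p^\times,\ \mu\in L^\times).
\end{equation}
In that case we fix such an expression.

\begin{defn}\label{defn:weight}
For $p\notin S$ and $\delta\in\cG_p$, let $k=\ord\gD(t)$ and define a set
$\cU_p(\delta)$ of real numbers as follows.
\begin{enumerate}[{\rm (a)}]
\item If $k=0$ and all $\ord\delta_j$ are even, $\cU_p(\delta)=\{1\}$.
\item If $k>0$ and $\delta_1$ is a square,
\[
\cU_p(\delta)=\{p^{-i/2}\mid0\le i\le k,\ i\equiv\ord c\bmod2\}.
\]
\item If $k>0$ is even, $\delta_1$ is a non-square of even order and
$\ord\delta_2\equiv k/2\bmod 2$, then $\cU_p(\delta)=\{p^{-k/4}\}$.
\item In all other cases $\cU_p(\delta)$ is empty.
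\end{enumerate}
Put $w_p(\delta)=\#\cU_p(\delta)$. For $v\in S\cup\{\infty\}$ put
$w_v(1)=\kappa_v$, and $w_v(\delta)=0$ for $\delta\ne1$. We define
\[
\cN(t)=\sum_{\delta\in\cG}\prod_vw_v(\delta).
\]
\end{defn}

Given a representative $\delta\in K_v^\times$, we define linear forms in
$\gamma\in K_v$ by $a_j=\sqrt{\delta_j}\,\gamma_j$. In case (b) we choose the
square roots so that $a_j=\sqrt c\,(\mu\gamma)_j$ for $j=2,3$. Writing
$\mu\gamma_L=\alpha+\beta\varpi$ with $\alpha,\beta\in\Q_p$, we then have
\begin{equation}\label{eq:alphabeta}
(a_2+a_3)^2=4c\alpha^2,\qquad(a_2-a_3)^2=4c\beta^2\varpi^2 .
\end{equation}

The next lemma allows us to drop the local conditions at finitely many places.

\begin{lem}\label{lem:coset}
Let $\Sigma\supset S\cup\{\infty\}$ be a finite set of places. Then
\[
\prod_{v\in\Sigma}\kappa_v\cdot\sum_{\delta\in\cG}\prod_{p\notin\Sigma}w_p(\delta)
\le c_0^{\#\Sigma}\,\cN(t).
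\]
\end{lem}
\begin{proof}
For $p\notin S$ the function $w_p$ is a sum of characteristic functions of
subgroups of $\cG_p$. This is clear if $k=0$. For $k>0$ let $U'$ be the subgroup
on which $\delta_1$ is a square. If $k$ is odd, then $w_p=\frac{k+1}2\mathbf 1_{U'}$.
If $k$ is even, then $w_p=\frac k2\mathbf 1_{U'}+\mathbf 1_{U''}$. Here $U''$
consists of the $\delta$ with $\ord\delta_1$ even for which $\ord\delta_2$ is
congruent modulo $2$ to $0$ or to $k/2$, according as $\delta_1$ is a square or
not. This is a subgroup.

Prescribe the class of $\delta$ at each $v\in\Sigma$, and expand the product
over $p\notin\Sigma$. Each term counts a set which is empty or a coset of a
subgroup of $\cG$. So the sum is largest when all the prescribed classes are
trivial. Since $\#\cG_v\ll1$ and $w_v(1)\ge\kappa_v/2$ for all $v$, the lemma
follows.
\end{proof}

For the rest of this section $(f_t)$ is the pencil of Section
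\ref{sec:parameter}. The root $\theta_j$ is a regular function of $r_j$, and
$\Phi$ has discriminant proportional to $\gD^3$ and no triple root. Hence
\begin{equation}\label{eq:theta}
|\theta_j|_v\ll\|t\|_v^2,\quad
|\theta_1-\theta_2|_v\asymp|\theta_1-\theta_3|_v\asymp\|t\|_v^2,\quad
|\theta_2-\theta_3|_v\asymp\|t\|_v^2\vartheta_v^3,
\end{equation}
with constants $1$ when $v=p\notin S$.

\begin{lem}\label{lem:goodprime}
Let $p\notin S$, and let $n,d\in\Z_p$ be coprime with $d\neq0$. Suppose that
$\lambda=n-d\theta$ has non-zero square norm, and write $\lambda=\delta\gamma^2$.
Then $w_p(\delta)\ge1$. Suppose further that $k=0$ or
$\min(\ord\lambda_2,\ord\lambda_3)\in3\Z$. Then for some $u\in\cU_p(\delta)$,
\[
|a_1|_p\le1,\qquad|a_2+a_3|_p\le u^3,\qquad|a_2-a_3|_p\le(\vartheta_p/u)^3 .
\]
\end{lem}
\begin{proof}
We have $a_j^2=\lambda_j$. If $\theta_i\not\equiv\theta_j$, then one of
$\lambda_i,\lambda_j$ is a unit. As the norm is a square, this settles the case
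$k=0$, and it shows that $\ord\lambda_1$ is even when $k>0$.

Let $k>0$. Put $A_\pm=(a_2\pm a_3)^2$ and
\[
\nu=\min(\ord\lambda_2,\ord\lambda_3)=\min(\ord A_+,\ord A_-).
\]
By \eqref{eq:theta} we have $\ord A_++\ord A_-=2\ord d+3k$. If $p\mid d$, then
$\nu=0$. So $\nu\le3k/2$ in all cases.

Suppose that $\delta_1$ is a square. Then $w_p(\delta)\ge1$. By
\eqref{eq:alphabeta}, $\ord A_+\equiv\ord c$ and $\ord A_-\equiv\ord c+k$ modulo
$2$. If $\nu=3i_0$, take $i=i_0$ when $\ord A_+=\nu$, and $i=k-i_0$ otherwise.
Then $u=p^{-i/2}$ has the required properties.

Suppose that $\delta_1$ is not a square. Then $a_2a_3$ generates the unramified
quadratic extension of $\Q_p$, and $A_+$ and $A_-$ are conjugate in it. So
$\nu=\ord d+3k/2$ is an integer. It follows that $d$ is a unit, $k$ is even and
$\nu=3k/2$. As $\ord\lambda_2+\ord\lambda_3$ is even, we are in case (c), and
$u=p^{-k/4}$ works.
\end{proof}

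\begin{prop}\label{prop:fibre}
Fix $t$ and $g$, and let $g_0$ be the prime-to-$S$ part of $g$. The number of
$(D,n)$ with $(t,g,D,n)\in\cP(X)$ is
\[
\ll g^\eps\Bigl(1+\log^+\frac{X^{1/2}}{g\|t\|}\Bigr)
\Bigl(1+\frac{X^{1/2}}{g_0^{1/3}\|t\|}\Bigr)\cN(t).
\]
\end{prop}
\begin{proof}
The ratio $n/d$ determines $D$ and $n$, by Definition \ref{defn:P} (1). Fix the
class of $\lambda$ in $\cG$ and a representative $\delta$, and write
$\lambda=\delta\gamma^2$. The coefficient of $\theta^2$ in $\delta\gamma^2$ is
zero. So $\gamma$ lies on the smooth conic
$\operatorname{Tr}(\delta\gamma^2/\Phi'(\theta))=0$, and its class in $\PP(K)$
determines $n/d$. We cover the possible $\gamma$ by adelic boxes. Volumes may be
computed with the measures
\[
da\Big/\prod_{i<j}|\theta_i-\theta_j|_v,
\]
which are $|\sqrt{\Nm\delta}|_v$ times the measures given by the basis
$1,\theta,\theta^2$.

Let $\Sigma$ consist of $\infty$, the primes of $S$ and the primes dividing $g$.
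For $p\notin\Sigma$, Lemma \ref{lem:goodprime} provides $w_p(\delta)$ boxes of
volume at most $1$.

Let $v\in\Sigma$. Let $d_v$ be an upper bound for $|d|_v\|t\|_v^2$, and restrict
$M=\max(|n|_v,d_v)$ to a dyadic range. We claim that $\gamma$ lies in
$O(\kappa_v)$ boxes of volume
\begin{equation}\label{eq:badbox}
\ll d_v^2M^{-1/2}\|t\|_v^{-6}\ll d_v^{3/2}\|t\|_v^{-6}.
\end{equation}
We use $(a_i-a_j)(a_i+a_j)=d(\theta_j-\theta_i)$ and \eqref{eq:theta}. If $M/d_v$
is large, then all $|a_j|_v\asymp M^{1/2}$. For suitable signs we then have
\[
|a_1|_v\ll M^{1/2},\quad|a_2\pm a_1|_v\ll d_vM^{-1/2},\quad
|a_3\pm a_2|_v\ll d_v\vartheta_v^3M^{-1/2}.
\]
If $M\ll d_v$, then all $|a_j|_v\ll d_v^{1/2}$, and we apply
\eqref{eq:hyperbola} to $a_2\pm a_3$. This proves the claim.

At $v=\infty$ take $d_v=Xg^2\|t\|^2$. As $M\ll X^2$, there are
$O(1+\log^+(X^{1/2}/g\|t\|))$ ranges, and the volume is
$O(X^{3/2}g^3\|t\|^{-3})$. At $p\in S$ take $d_p=|g|_p^2$. There are
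$O(1+\ord g)$ ranges, and the volume is $O(|g|_p^3)$. At $p\mid g_0$, Definition
\ref{defn:P} (4) allows us to take $(d_p,M)=(|g|_p^2,1)$, or else
$(d_p,M)=(p^{-3},p^{-3})$ with $|g|_p=p^{-1}$. In both cases the volume
\eqref{eq:badbox} is $O(|g|_p^4)$.

Each adelic box therefore has volume $O(g^\eps X^{3/2}\|t\|^{-3}g_0^{-1})$. Apply
Lemma \ref{lem:box} (2) to each box, and sum over $\delta$ by Lemma
\ref{lem:coset}.
\end{proof}

\section{Resultants and conics}\label{sec:conic}

In this section $(f_t)$ is any regular pencil. We prove the following.

\begin{thm}\label{thm:N}
We have $\sum_t\cN(t)\ll T^2$, where $t$ runs through the primitive vectors with
$\|t\|\le T$ and $\gD(t)\ne0$.
\end{thm}

For a binary quadratic form $q$, let $\Delta(q)$ be its discriminant and let
$R_q(t)$ be the resultant of $f_t$ and $q$. Then $R_q$ is a binary quadratic
form in $t$. If $q=b(r-\beta_1)(r-\beta_2)$, then
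$R_q(t)=b^3f_t(\beta_1)f_t(\beta_2)$. Hence $R_q$ has discriminant
$\Delta(q)B(q)^2$, where
\[
B(q)=b^2\,\frac{P_1(\beta_1)P_2(\beta_2)-P_1(\beta_2)P_2(\beta_1)}{\beta_1-\beta_2}
\]
is a non-zero integral quadratic form in the coefficients of $q$. For a vector
$\varrho$ put $t(\varrho)=(P_1(\varrho),P_2(\varrho))$, and let $q_\varrho$ be
the quotient of $f_{t(\varrho)}$ by the linear form vanishing at $\varrho$. The
map $\varrho\mapsto q_\varrho$ from $\PP^1$ to $\PP^2$ is injective, has degree
two and has no base point, and $B(q_\varrho)=0$. So $B=0$ is a smooth conic
parameterized by $\varrho$. It is not the conic $\Delta=0$. Thus Lemma
\ref{lem:sieve} applies to $F=B\Delta$.

We call $(t,q)$ \emph{admissible} if $q$ is integral, $\Delta(q)\neq0$, $R_q(t)$
is a non-zero square, and the following condition holds.
\begin{itemize}
\item[$(*)$] If $p\notin S$ and $\varrho$ is a primitive root vector of $f_t$
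over $\Z_p^\nr$ which is a simple root modulo $p$, then $\ord q(\varrho)$ is even.
\end{itemize}
Suppose that $p\notin S$ and $p\nmid\Delta(q)$, and let $\beta_1,\beta_2$ be
primitive root vectors of $q$ over $\Z_p^\nr$. Then $(*)$ implies that
\begin{equation}\label{eq:parity}
\text{$\ord f_t(\beta_1)$ and $\ord f_t(\beta_2)$ are not both odd.}
\end{equation}
For otherwise $\beta_1$ and $\beta_2$ are distinct roots of $f_t$ modulo $p$.
One of them, say $\beta_1$, is simple and lifts to a root $\varrho$, and then
$\ord q(\varrho)=\ord f_t(\beta_1)$ is odd.

Put $Q=c_0T^{2/3}$ and
\[
m(q)=\Bigl(1+\log^+\frac{Q^2}{|\Delta(q)|}\Bigr)
\prod_{p\in S}(1+\ord\Delta(q))
\prod_{p\notin S}\Bigl(1+\Bigl\lfloor\frac{\ord\Delta(q)}2\Bigr\rfloor\Bigr).
\]

\begin{lem}\label{lem:represent}
If $c_0$ is large enough, $f_t$ is irreducible and $\|t\|\le T$, then
\[
\sum_{1\ne\delta\in\cG}\prod_vw_v(\delta)
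\ll\sum_{\substack{\|q\|\le Q\\(t,q)\ \mathrm{admissible}}}m(q).
\]
\end{lem}
\begin{proof}
Let $\varrho=(r,1)\in K^2$ be a root of $f_t$, and let $f_0$ be the leading
coefficient of $f_t$. Evaluation at $\varrho$ identifies the rational binary
quadratic forms with $K$. Fix a representative $\delta$ of a class with non-zero
weight. For $\gamma\in K^\times$ define $q$ by $q(\varrho)=\delta\gamma^2$. Then
$R_q(t)=f_0^2\Nm(\delta\gamma^2)$ is a non-zero square. The weights force $(*)$.
If $\Delta(q)=0$, then $\delta$ is a rational number times a square, and hence
$\delta=1$ in $\cG$.

In the local variables of Section \ref{sec:local}, $\varrho$ becomes
$\ell_v\cdot(r_j,1)$ for some $\ell_v\in K_v^\times$ with
$|f_0\Nm\ell_v|_v\asymp\|t\|_v$. We now evaluate the forms $a_j$ at
$\gamma/\ell_v$, so that $a_j^2=q(r_j)$ in the local variables. Consider the boxes
\[
\mathcal B_v(u):\qquad
|a_1|_v\le1,\quad|a_2+a_3|_v\le u,\quad|a_2-a_3|_v\le\vartheta_v/u .
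\]
For $p\notin S$ we take $u\in\cU_p(\delta)$. The $da$-volume is then exactly
$\vartheta_p$. In case (b) this follows from \eqref{eq:alphabeta}, since the
parity of $i$ allows both bounds to be attained. In cases (a) and (c) the
algebra $K_p$ is unramified, and the orders of the $\delta_j$ have the parities
needed to attain the bounds $|a_1|_p\le1$ and
$|a_2|_p,|a_3|_p\le\vartheta_p^{1/2}$.

For $v\in S\cup\{\infty\}$ the element $\delta$ is a square in $K_v$, and we take
the $a_j$ to be the conjugates of $\sqrt\delta\,\gamma/\ell_v$. If $\vartheta_v$
is small, then $r_1\in\Q_v$, and we let $u$ run through the powers of $2$ in
$[\vartheta_v,1]$. Otherwise we take only $u=1$. This gives $\asymp\kappa_v$
values of $u$, and each box has $da$-volume $\asymp\vartheta_v$. We dilate the
archimedean boxes by $Q_1^{1/2}$, where $Q_1\asymp T^{2/3}$.

The measure given by the basis $1,r,r^2$ is
\[
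da\Big/\Bigl|\sqrt{\Nm\delta}\cdot\Nm\ell_v\cdot\prod_{i<j}(r_i-r_j)\Bigr|_v .
\]
By \eqref{eq:roots} and the product formula, each choice of $(u_v)_v$ gives an
adelic box of volume $\asymp Q_1^{3/2}/\|t\|$. If $Q_1/T^{2/3}$ is large enough,
Lemma \ref{lem:box} (1) gives a non-zero $\gamma$ in it. On $\mathcal B_v(u)$
the values $q(r_j)$ and the divided difference $(q(r_2)-q(r_3))/(r_2-r_3)$ are
bounded, and they are integral if $v=p\notin S$. By interpolation, after
multiplication by a fixed square, $q$ is integral and $\|q\|\le Q$.

The form $q$ determines $\delta$, and it determines $\gamma$ up to sign. It
remains to bound the number of $(u_v)_v$ giving the same $q$. Suppose that
$\gamma$ lies in $\mathcal B_v(u)$ and in $\mathcal B_v(u/Y)$ with $Y>1$. Then
\[
|a_2\pm a_3|_v\le1/Y,\qquad\vartheta_v\le1/Y,\qquad
|a_2^2-a_3^2|_v\le\vartheta_v/Y.
\]
Hence $|q(r_2)|_v\ll Y^{-2}$ and $|q'(r_2)|_v\ll Y^{-1}$. It follows that
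$|\Delta(q)|_v\ll Y^{-2}$, with an extra factor $Q^2$ at $v=\infty$. For
$p\notin S$ the constant is $1$, and the ratios of elements of $\cU_p(\delta)$
are integral powers of $p$. So the number of $(u_v)_v$ is $O(m(q))$.
\end{proof}

We write $q=hq_0$ with $h\ge1$ and $q_0$ primitive. If $p\notin S$,
$p\nmid h$ and $\ord F(q_0)=1$, then $R_q$ has rank one modulo $p$. Let
$\chi_p(q)=\pm1$ be the quadratic character of its non-zero values. Since $R_q$
is cubic in $q$, we have
\begin{equation}\label{eq:scaling}
\chi_p(cq)=\Bigl(\frac cp\Bigr)\chi_p(q)\qquad(c\in\Z_p^\times).
\end{equation}

\begin{lem}\label{lem:conic}
Let $F(q_0)\ne0$. The number of primitive $t$ with $\|t\|\le T$ and $(t,q)$
admissible is
\[
\ll c_0^{\omega(h)}\Bigl(1+\frac T{\|q_0\|^{3/2}}\Bigr)
\Bigl(1+\log^+\frac{\|q_0\|^4}{|F(q_0)|}\Bigr)\prod_pr_p .
\]
Here $r_p=1$ if $p\nmid F(q_0)$. If $p\notin S$ and $\ord F(q_0)=1$, then
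$r_p=1+\chi_p(q)$ for $p\nmid h$ and $r_p=1$ for $p\mid h$. In all other cases
$r_p=c_0(1+\ord F(q_0))$.
\end{lem}
\begin{proof}
We count points $(t_1,t_2,y)$ on the conic $y^2=R_q(t)$. At each place make a
bounded change of the variables $t$, unimodular if $v=p\notin S$, such that
$R_q=At_1^2+A't_2^2$ with $|A'|_v\le|A|_v$. As the pencil has no base point,
\[
|A|_v\asymp\|q\|_v^3,\qquad|AA'|_v\asymp|\Delta(q)B(q)^2|_v,
\]
with equalities for $p\notin S$. Put $T_\infty=T$ and $T_p=1$. We apply
\eqref{eq:hyperbola} to
\[
(y-\sqrt A\,t_1)(y+\sqrt A\,t_1)=A't_2^2,\qquad|t_2|_v\ll T_v .
\]
This covers our points by $O(1+\log_v|A/A'|_v)$ boxes of volume
$O(T_v^3|A'|_v|A|_v^{-1/2})$, and the constant in the volume is $1$ for
$p\notin S$. If $p\notin S$ and $p\nmid F(q_0)$, one box suffices. By the product
formula each adelic box has volume $O(T^3\|q_0\|^{-9/2})$. In view of Lemma
\ref{lem:box} (2), it remains to show that $1+\chi_p(q)$ boxes suffice when
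$p\notin S$, $p\nmid h$ and $\ord F(q_0)=1$.

We claim that $p\nmid t_1$ in this case. Suppose that $p\mid t_1$. Then $t_2$ is
a unit. If $\ord\Delta(q)=1$, then $\ord R_q(t)=1$, which is impossible for a
square. If $\ord B(q)=1$, the linear forms $t\mapsto f_t(\beta_j)$ are non-zero
modulo $p$ and their determinant has order one. Since $p\mid R_q(t)$, both values
$f_t(\beta_j)$ are divisible by $p$, and one of them has order exactly one.
Their product has even order, so both orders are odd. This contradicts
\eqref{eq:parity}.

So $t_1$ is a unit and $y^2\equiv At_1^2\pmod{A'}$. This is impossible if
$\chi_p(q)=-1$. Otherwise $y\equiv\pm\sqrt A\,t_1\pmod{A'}$, which gives two
boxes of volume $|A'|_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:N}]
We always have $\prod_vw_v(\delta)\ll T^\eps$. If $f_t$ is reducible, then $t$ is
$t(\varrho)$ divided by a bounded integer, for a primitive $\varrho$. So there
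are $O(T^{2/3})$ such $t$. For these, $K_t$ is a product of $\Q$ and a quadratic
algebra, and genus theory gives $\cN(t)\ll T^\eps$.

For $p\notin S$ we have $w_p(1)=1+\lfloor\ord\gD(t)/2\rfloor$. Hence the terms
$\delta=1$ contribute $O(T^2)$, by Lemma \ref{lem:sieve} applied to $\gD$.
By Lemma \ref{lem:represent}, it remains to sum $m(q)$ over the admissible
pairs with $\|t\|\le T$ and $\|q\|\le Q$.

Suppose first that $B(q)\ne0$. We have
\[
m(q)\ll h^\eps\Bigl(1+\log\frac Q{\|q_0\|}\Bigr)
\Bigl(1+\log^+\frac{\|q_0\|^4}{|F(q_0)|}\Bigr)\prod_pm_p,
\]
where $m_p=1+\ord F(q_0)$ for $p\in S$ and
$m_p=1+\lfloor\ord F(q_0)/2\rfloor$ for $p\notin S$. For fixed $h$, the functions
$m_pr_p$ of $q_0$ satisfy the hypotheses of Lemma \ref{lem:sieve}, uniformly in
$h$. Indeed (c) follows from \eqref{eq:scaling}. Summing over dyadic ranges
$\|q_0\|\asymp Q'$ and using Lemma \ref{lem:conic}, we obtain
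\begin{align*}
&\ll\sum_hh^\eps\sum_{Q'\le Q/h}\Bigl(1+\log\frac Q{Q'}\Bigr)
\bigl(Q'^3+TQ'^{3/2}\bigr)\\
&\ll\sum_hh^{2\eps}\bigl(Q^3h^{-3}+TQ^{3/2}h^{-3/2}\bigr)\ll T^2 .
\end{align*}

Suppose finally that $B(q)=0$. Then $q_0$ is proportional to $q_\varrho$ for a
primitive $\varrho\in\Z^2$, and $\|q_0\|\asymp\|\varrho\|^2$. It divides $f_{t'}$
for a primitive $t'$ with $\|t'\|\asymp\|\varrho\|^3\ll T$. Put
$[t,t']=t_1t_2'-t_2t_1'$. Then $R_q(t)=ch^3[t,t']^2$, where $c$ depends only on
$q_0$. So $h$ lies in one square class and takes $O(Q^{1/2}/\|\varrho\|)$ values.

If $p\notin S$ and $p\nmid\Delta(q)$, both $f_t(\beta_j)$ have the same order as
$[t,t']$, and this order is even by \eqref{eq:parity}. So $[t,t']$ lies in one of
$O(T^\eps)$ square classes and takes $O(T^\eps(T\|t'\|)^{1/2})$ values. Each value
is taken by $O(T/\|t'\|)$ vectors $t$. Since $m(q)\ll T^\eps$, these pairs
contribute
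\[
\ll T^{3/2+2\eps}Q^{1/2}\sum_\varrho\|\varrho\|^{-5/2}\ll T^{11/6+2\eps}.\qedhere
\]
\end{proof}

\section{Mean value theorems}\label{sec:mean}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:parameter} it suffices to show that $\#\cP(X)\ll X$.
For fixed $g$, sum the bound of Proposition \ref{prop:fibre} over dyadic ranges
of $\|t\|\ll X^{1/2}/g$, using Theorem \ref{thm:N}. This gives
\[
\#\cP(X)\ll X\sum_{g\ge1}g^\eps\Bigl(\frac1{g^2}+\frac1{g\,g_0^{1/3}}\Bigr).
\]
The series converges for small $\eps$, because $g/g_0$ is composed of primes of
the finite set $S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The $3$-torsion of the Tate--Shafarevich group is a quotient of $\Sel_3(E_D)$,
so (1) is immediate. For (2), class field theory identifies the homomorphisms
with Galois invariant unramified classes in $H^1(k_D,E_D[3])$. The group
$H^2(\Gal(k_D/\Q),E_D[3])$ has bounded order. Hence a subgroup of bounded index
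consists of restrictions of classes over $\Q$. These lie in $\cH(D)$, since
$k_D$ is unramified at the primes $p\notin S$ not dividing $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pencil}]
By Theorem \ref{thm:N} it suffices to show that $\#\Cl(K_t)[2]\ll\cN(t)$. The
group of $\delta\in K_t^\times/K_t^{\times2}$ generating the square of an ideal
maps onto $\Cl(K_t)[2]$. Those which are trivial at $S\cup\{\infty\}$ form a
subgroup of bounded index, and it is contained in $\cG$. Let $\delta$ lie in this
subgroup, let $p\notin S$, and put $k=\ord\gD(t)$. If $k=0$, then
$w_p(\delta)=1$. If $k$ is odd, then $L$ is ramified, so $\delta_1$ is a square
and $w_p(\delta)\ge1$. If $k>0$ is even, the condition that $\delta_1$ be a square
has index at most two. Under this condition $w_p(\delta)=k/2+1\ge2$, which
compensates for the index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hesse}]
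A rational change of the parameter $t$ does not affect the statement. So we may
take $C_t$ to be the curve $t_2s_1-t_1s_2=0$, with origin $O$. On $C_t$ write
$s=\mu t$. The map $(e/\mu^2,J/\mu^3)$ is the quotient by $C_t[3]$. Hence $C_t$
is isomorphic to $y^2=\Phi(x;t)$.

The map $x\mapsto x-\theta$ embeds $\Sel_2(C_t)$ in $\cG$. Let $p\notin S$. The
local image is generated by, and indeed consists of, the classes of $x-\theta$
with $x\in\Q_p$ and $\Phi(x;t)$ a non-zero square, since such points are dense.
This class is trivial if $x\notin\Z_p$. If $x\in\Z_p$, it satisfies $w_p\ge1$ by
Lemma \ref{lem:goodprime}. Lemma \ref{lem:coset} with $\Sigma=S\cup\{\infty\}$
now gives $\#\Sel_2(C_t)\ll\cN(t)$, and Theorem \ref{thm:N} applies.
\end{proof}

\end{document}
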